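\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\hn}{\mathfrak{m}}
\newcommand{\veps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remarks}[section]

\title{One fillable contact structure implies infinitely many}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a closed manifold of dimension at least five which carries one exactly fillable contact structure carries infinitely many, all in the same homotopy class of almost contact structures. The same holds for Weinstein fillings, strong fillings and semipositive weak fillings. Earlier results of Fauck and Lazarev need a condition on the first Chern class, together with either a finiteness condition on the Reeb dynamics or a Weinstein filling. We need none of these. The structures are distinguished by the least number of handles of a filling: if a flexible Weinstein domain $F^{2n}$ is bounded by a sphere, then for any contact manifold $\Sigma$, every strong filling of $\Sigma\#\partial F$ has at least $1+b_n(F)$ handles.
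\end{abstract}

\section{Introduction}
\subsection{Main results}
All contact manifolds $(\Sigma,\xi=\ker\alpha)$ below are closed, cooriented and of dimension $2n{-}1\geq5$. A compact symplectic manifold $(W,\omega)$ with oriented boundary $\Sigma$ is a \emph{weak filling} if $\omega+t\,d\alpha$ is non-degenerate on $\xi$ for all $t\geq0$ (see \cite{MNW}). It is a \emph{strong filling} if $\omega$ has a primitive near $\Sigma$ which restricts to a contact form for $\xi$, and an \emph{exact filling} if this primitive exists on all of $W$. For Weinstein and flexible Weinstein domains see \cite{CE}. We call $W$ \emph{semipositive} if no $A\in\pi_2(W)$ has $\omega(A)>0$ and $3{-}n\leq c_1(A)<0$. A filling is \emph{admissible} if it is strong, or weak and semipositive. Contact structures are \emph{formally homotopic} if they are homotopic as almost contact structures. We write $\#$ for the contact connected sum and $\natural$ for the boundary connected sum.

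Ustilovsky \cite{Ust} found infinitely many formally homotopic, Weinstein fillable contact structures on $S^{4j+1}$. There are two main generalizations of this to other manifolds.

Fauck \cite[Thm.~1.1]{Fau} obtains infinitely many exactly fillable structures on $\Sigma$ from one exact filling $V$ of $(\Sigma,\xi)$. He assumes that $\pi_1(\Sigma)\to\pi_1(V)$ is injective, that $c_1(V)$ vanishes on spheres and that $\xi$ is asymptotically finitely generated in some degree. His structures are formally homotopic to $\xi$ when $\dim\Sigma\equiv1\bmod4$.

Lazarev \cite[Thm.~1.9]{Laz} controls the formal homotopy class in all dimensions, but assumes that $c_1(\xi)=0$ and that there is an (almost) Weinstein filling. For Weinstein fillable $\xi$ with torsion $c_1$ and $\dim\Sigma\geq7$, Bowden, Gironella, Moreno and Zhou \cite[Thm.~E]{BGMZ} later produced infinitely many structures which are exactly but not Weinstein fillable.

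We prove that fillability alone suffices.

\begin{theorem}\label{thmmain}
Let $(\Sigma,\xi)$ be a closed contact manifold with $\dim\Sigma\geq5$. Suppose that it has a filling of one of the following types: Weinstein, exact, strong, semipositive weak. Then $\Sigma$ carries infinitely many pairwise non-contactomorphic contact structures which are all formally homotopic to $\xi$ and all have a filling of the same type.
\end{theorem}

\begin{remark}~
\begin{itemize}
\item The statement is false in dimension $3$, since $S^3$ has only one tight contact structure.
\item If the given filling is flexible, so are the new ones. By the existence theorem for flexible structures \cite{CE}, every almost contact manifold of dimension at least $5$ with an almost Weinstein filling thus carries infinitely many flexibly fillable contact structures. This is Lazarev's conclusion without the hypothesis $c_1=0$.
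\item In dimension $5$ every weak filling is semipositive. In higher dimensions we make no claim about weak fillings which are not admissible.
\item Virtual counts of curves are quoted only for strong fillings which are not semipositive. The other cases, in particular the exact one, use classical transversality.
\end{itemize}
\end{remark}

The proofs in \cite{Fau,Laz,BGMZ} compare ranks of Symplectic Homology in a fixed degree. For a general $\xi$ there is no integer grading, and when there is one, the ranks may all be infinite. We use instead a number which is finite for trivial reasons. For a compact manifold $W$ let $\hn(W)$ be the least number of handles in a handle decomposition of $W$. Our invariant is the minimum of $\hn(W)$ over all admissible fillings, and the work lies in the following lower bound.

\begin{theorem}\label{thmbound}
Let $F$ be a flexible Weinstein domain of dimension $2n\geq6$ whose boundary is diffeomorphic to $S^{2n-1}$. Let $\Sigma$ be any closed contact manifold of dimension $2n{-}1$. Then every admissible filling $W$ of $\Sigma\#\partial F$ satisfies
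\[\hn(W)\geq1+b_n(F).\]
\end{theorem}

\begin{remark}~
\begin{itemize}
\item Such an $F$ is $(n{-}1)$-connected and has $\hn(F)=1+b_n(F)$. The estimate is therefore sharp when $\Sigma$ is the standard sphere.
\item The closest earlier result is due to Zhou \cite[Thm.~1.1]{Zho}: an exact filling of $\partial F$ itself with vanishing rational $c_1$ has the same intersection form as $F$. In some cases he removes the condition on $c_1$. He also reports an independent approach by Eliashberg, Ganatra and Lazarev. The idea that Reeb orbits of index $1$ detect the middle homology of a filling comes from \cite{Laz,Zho}. What is new in Thm.~\ref{thmbound} is that $\Sigma$ is arbitrary, that $c_1(W)$ is arbitrary and that $W$ need not be exact.
\end{itemize}
\end{remark}

Both theorems follow from four propositions. The first two are known.

\begin{proposition}[Lazarev, {\cite[Thm.~1.9]{Laz}}]\label{propsphere}
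For every $n\geq3$ there is a flexible Weinstein domain $F^{2n}$ with $b_n(F)>0$ whose boundary is $S^{2n-1}$ with a contact structure formally homotopic to $\xi_{std}$.
\end{proposition}

\begin{proposition}[Massot--Niederkr\"uger--Wendl, \cite{MNW}]\label{propL}
For every $n\geq 3$ there are a closed connected manifold $M$ with universal cover $\R^{2n-1}$ and a Liouville domain $L\cong[-1,1]\times M$ whose boundary components $M_\pm$ have no contractible closed Reeb orbits.
\end{proposition}

We fix $L$ and put $m:=\hn(M)$, a number which depends only on $n$. For $F$ as in Thm.~\ref{thmbound} we write
\[S:=\partial F,\qquad Z:=M_+\#S.\]
The third proposition moves the summand $S$ away from $\Sigma$, whose Reeb dynamics are unknown, and onto $M_+$. The fourth is the Floer theoretic estimate.

\begin{proposition}\label{propmove}
Let $W$ be a connected admissible filling of $\Sigma\#S$. Then $Z\sqcup(\Sigma\#M_-)$ has an admissible filling $W'$, strong along $Z$, such that $(W',Z)$ is diffeomorphic to $(W\natural L,M_+)$. Here the $1$-handle is attached to $L$ along $M_-$. If $W$ is exact or semipositive, so is $W'$.
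\end{proposition}

\begin{proposition}\label{propfloer}
Let $\Sigma'$ be any contact manifold and let $W'$ be a connected admissible filling of $Z\sqcup\Sigma'$, strong along $Z$, such that $\pi_1(Z)\to\pi_1(W')$ is injective. If $W'$ is obtained from a collar of $Z$ by attaching $k$ smooth handles, then $k\geq b_n(F)-5m$.
\end{proposition}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmbound}}}]
We may discard components of $W$ and assume that it is connected. The manifold $W\natural L$ is obtained from a collar of $M_+$ by attaching $\hn(W)+1$ handles, and $\pi_1(M_+)$ is a free factor of its fundamental group. Props.~\ref{propmove} and \ref{propfloer} give
\[\hn(W)\geq b_n(F)-5m-1.\tag{$\ast$}\]
To remove the constant, join $j$ copies of $W$ by $j{-}1$ one-handles, attached to the boundary components which contain the summand $S$. By Sec.~\ref{secglue}, the result is an admissible filling of $\Sigma''\#\partial(\natural^jF)$ for some contact manifold $\Sigma''$. Each new $1$-handle cancels a $0$-handle, and $\natural^jF$ is again flexible with a sphere as boundary. Applying $(\ast)$ to this filling yields
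\[1+j\big(\hn(W)-1\big)\geq j\cdot b_n(F)-5m-1.\]
Divide by $j$ and let $j\to\infty$.
\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Theorem \ref{thmmain}}}]
Let $V$ be the given filling and take $F$ from Prop.~\ref{propsphere}. As in \cite{Laz}, consider the connected sums $\Sigma_N:=\Sigma\,\#\,N{\cdot}S$ with $N$ copies of $S$. Each $\Sigma_N$ is the manifold $\Sigma$ with a contact structure formally homotopic to $\xi$. It is filled by $V\natural(\natural^NF)$, which has the same type as $V$ (see Sec.~\ref{secglue}). The minimum of $\hn$ over the admissible fillings of $\Sigma_N$ is therefore finite. It is invariant under all contactomorphisms, since reversing the coorientation corresponds to replacing $\omega$ by $-\omega$. By Thm.~\ref{thmbound} it is larger than $N$. Hence it takes infinitely many values.
\end{proof}

\begin{remark}
If $\Sigma$ is connected, then no two of the $\Sigma_N$ are contactomorphic. We use the periodicity argument from the proof of \cite[Thm.~1.1]{Fau}. A coorientation preserving contactomorphism between $\Sigma_N$ and $\Sigma_{N+l}$, $l>0$, gives $\Sigma_N\cong\Sigma_N\#\,l{\cdot}S$. A reversing one, applied twice, gives $\Sigma_N\cong\Sigma_N\#\,l{\cdot}\overline S\,\#\,l{\cdot}S$, where $\overline S$ has the opposite coorientation. In both cases iteration splits off arbitrarily many copies of $S$ from the fillable manifold $\Sigma_N$. This contradicts Thm.~\ref{thmbound}.
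\end{remark}

\subsection{Structure of the paper}
Section \ref{secfloer} defines a linear map $\Theta$ by counting Floer cylinders in the symplectization of $Z$, and shows that $\rk\Theta\leq k+m$ for every filling as in Prop.~\ref{propfloer}. Of the Floer theory of this unknown filling, only the relation $\partial^2=0$ is used. We work with the V-shaped Hamiltonians of \cite{CFO}, and we stretch the neck as in \cite{CO,Laz,Zho,BGMZ}.

Section \ref{seccob} proves Prop.~\ref{propmove} and involves no holomorphic curves. Section \ref{secmodel} recalls the domain $L$ and shows, by a computation in the known filling $L\natural F$, that $\rk\Theta\geq b_n(F)-4m$. The two estimates for $\Theta$ give Prop.~\ref{propfloer}.

\section{Floer cylinders near a convex boundary}\label{secfloer}
\subsection{Setup}\label{secsetup}
The manifold $Z$ is diffeomorphic to $M$. Thus $\pi_2(Z)=0$, and contractible orbits have well-defined Conley--Zehnder indices. In this section we assume that we are given a non-degenerate contact form $\alpha$ on $Z$ and a number $a>0$, not the period of a closed Reeb orbit, such that
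\[\text{every contractible Reeb orbit $\gamma$ of period at most $3a$ has }\mu_{CZ}(\gamma)\geq1.\tag{R}\]
Such a pair is chosen in Sec.~\ref{secchoice}.

\paragraph{The data on the symplectization.}
Let $\widehat Z=(0,\infty)\times Z$ with $\omega=d(r\alpha)$, and let $R_\alpha$ be the Reeb field. Fix a compatible almost complex structure $J$ which is invariant under dilations of $r$, preserves $\ker\alpha$ and maps $r\partial_r$ to $R_\alpha$. Our signs are those of \cite{Fau}: $\omega(\cdot,X_H)=dH$ and $\A(x)=\int x^*(r\alpha)-\int H\,dt$. A \emph{cylinder from $x$ to $y$} is a solution on $\R\times S^1$ of
\begin{equation}\label{eqfloer}
\partial_su+J(\partial_tu-X_H)=0
\end{equation}
with $\partial_su\not\equiv0$, which tends to the $1$-periodic orbit $x$ as $s\to+\infty$ and to $y$ as $s\to-\infty$. Its energy is $\int|\partial_su|^2$. In $\widehat Z$ this equals $\A(x)-\A(y)$.

Choose $\tau>0$ such that $3\tau$ is smaller than $a$ and than all periods of $\alpha$. For small $\delta>0$ choose a smooth function $h(r)$ with $h(1)=0$ and
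\begin{gather*}
h'=-\tau\ \text{ on }(0,1],\qquad h''<0\ \text{ on }(1,1{+}\delta),\qquad h'=-a\ \text{ on }[1{+}\delta,1{+}2\delta],\\
h''>0\ \text{ on }(1{+}2\delta,1{+}3\delta),\qquad h'=a\ \text{ on }[1{+}3\delta,\infty).
\end{gather*}
Then $X_h=h'R_\alpha$, and an orbit on level $r$ has action $h'(r)+O(\delta)$. Let $H$ be the usual small time-dependent perturbation of $h$, with compact support in $\{h''\neq0\}$. It splits each circle of non-constant $1$-periodic orbits into two non-degenerate ones, and it splits the minimum of $h$ into the $m$ critical points of a minimal Morse function on $Z$.

The contractible $1$-periodic orbits of $H$ form four finite sets. In the table, $\gamma$ runs over the contractible Reeb orbits of period less than $a$, and $\mu$ is the Conley--Zehnder index computed in $\widehat Z$.
\begin{center}
\begin{tabular}{c|c|c|c|c}
set&region&orbits&action&index $\mu$\\\hline
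$Q$&$h''<0$&$\gamma$ backwards&in $(-a,-2\tau)$&$-\mu_{CZ}(\gamma)-1,\ -\mu_{CZ}(\gamma)$\\
$P_-$&$h''>0$&$\gamma$ backwards&in $(-a,-2\tau)$&$-\mu_{CZ}(\gamma),\ -\mu_{CZ}(\gamma)+1$\\
$P_0$&$h''>0$&$m$ constants&in $(-\tau,\tau)$&\\
$P_+$&$h''>0$&$\gamma$ forwards&in $(2\tau,a)$&$\mu_{CZ}(\gamma),\ \mu_{CZ}(\gamma)+1$
\end{tabular}
\end{center}
We take $\delta$ and the perturbation so small that these action bounds hold and that $H>-\tau/8$ everywhere. By (R),
\begin{equation}\label{eqdegrees}
\mu\geq1\text{ on }P_+,\qquad\mu\leq0\text{ on }P_-,\qquad\mu\leq-1\text{ on }Q.
\end{equation}
Put $P=P_-\cup P_0\cup P_+$. We call $(x,y)$ a \emph{local pair} if $x,y\in P$ or if $x,y\in P_-\cup Q$.

We also need cylinders $v$ in $\widehat Z$ from $x$ to $y$ with finitely many punctures, at which $r\to0$ and $v$ is asymptotic to contractible Reeb orbits $\gamma_i$. With the punctures free to move, their Fredholm index is
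\begin{equation}\label{eqindex}
\ind v=\mu(x)-\mu(y)-\sum_i\big(\mu_{CZ}(\gamma_i)+n-3\big),
\end{equation}
see \cite{BO} and \cite[Sec.~9.5]{CO}. The ends $s\to\pm\infty$ of $v$ lie in $\{h''\neq0\}$, and the transversality argument of \cite[Thm.~5.1]{FHS} applies on these ends. After a further small generic perturbation of $H$ in this region, vanishing to second order along the orbits, all cylinders with or without punctures are therefore regular. Because of the shift in $s$, they all have $\ind v\geq1$.

The data $(H,J)$ on $\widehat Z$ are now fixed, and so are the orientation choices at the orbits in $P\cup Q$ which determine the signs of cylinders. None of them depends on a filling.

\paragraph{The extension to a filling.}
Let $W'$ and $k$ be as in Prop.~\ref{propfloer}. Multiply the symplectic form by a small constant and let $X$ be the completion. Then $X$ contains $[\frac18,\infty)\times Z$ with $\omega=d(r\alpha)$. Its other end is $[1,\infty)\times\Sigma'$ with $\omega=\eta+d(\rho\beta)$, where $\beta$ is a contact form and $\eta$ is a closed $2$-form on $\Sigma'$ (see Sec.~\ref{secglue}). For strong fillings we take $\eta=0$. Let $X_0$ be the complement of $(\frac14,\infty)\times Z$. Sets of the form $\{r\leq c\}$ in $X$ are meant to include $X_0$.

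On $[\frac14,\infty)\times Z$ we use $H$ and $J$ from above. Choose a Morse function $g$ on $X_0$ with $k$ critical points which, up to constants, equals $-r$ on $[\frac18,\frac14]\times Z$ and $\rho$ on the other end. Extend $H$ over $[\frac18,\frac14]\times Z$ as a function of $r$ with slope between $-\tau$ and $-\kappa$, and over the rest of $X_0$ as $\kappa g+const$.

The field $X_g$ has no zeros on the end $\Sigma'$ and converges to $R_\beta$ as $\rho\to\infty$. So for small $\kappa>0$ the only $1$-periodic orbits in $X_0$ are the $k$ critical points of $g$, they are non-degenerate, and $\kappa$ is not a period of $\beta$. Call the set of these critical points $I$. As $\pi_1(Z)\to\pi_1(X)$ is injective, the contractible $1$-periodic orbits in $X$ are exactly the elements of $I\cup P\cup Q$.

Extend $J$ to a compatible structure on $X$, dilation invariant near $r=\frac14$. Far out on the end $\Sigma'$ take the structure which polar decomposition assigns to $\omega$ and a dilation invariant metric. Its pull-backs under $\rho\mapsto R\rho$ converge in $C^\infty_{loc}$ as $R\to\infty$.

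Finally we stretch the neck. For small $\veps>0$ choose a diffeomorphism $[\frac14,\frac12]\to[\veps,\frac12]$ which is $r\mapsto4\veps r$ near $\frac14$ and the identity near $\frac12$. Let $J_\veps$ be the pull-back of $J$ on $[\frac14,\frac12]\times Z$, and $J_\veps=J$ elsewhere. This structure is compatible with $\omega$. Since $X_H=-\tau R_\alpha$ on the neck, the diffeomorphism identifies equation (\ref{eqfloer}) for $J_\veps$ on $[\frac14,\infty)\times Z\subset X$ with equation (\ref{eqfloer}) for $J$ on $[\veps,\infty)\times Z\subset\widehat Z$. Curves in $X$ always refer to $J_\veps$.

\subsection{Two no-escape lemmas}
The first lemma is a crossing energy estimate of the kind used in \cite{Ush,Hei}.

\begin{lemma}\label{lemcross}
For all sufficiently large $R$, independently of $\veps$, no cylinder and no non-constant holomorphic sphere of energy at most $2a$ meets $\{r=R\}\cup\{\rho=R\}$. This stays true if $X$ and its data are changed arbitrarily beyond the level $2R$.
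\end{lemma}
\begin{proof}
Consider the collar between the levels $R/2$ and $2R$ in either end. Divide $\omega$, $H$ and the radial coordinate by $R$. This does not change (\ref{eqfloer}), and the energy bound becomes $e=2a/R$. As $R\to\infty$, the data on the rescaled collar converge in $C^\infty$. The fields $X_H$ are tangent to the levels, and their limit, $aR_\alpha$ or $\kappa R_\beta$, has no $1$-periodic orbits. By Arzel\`a--Ascoli there is $c>0$ such that, for large $R$, every loop $w$ meeting the levels in $[\frac34,\frac32]$ satisfies $\int|\dot w-X_H|^2\geq c$. Here we integrate only over the part of $w$ in the collar.

Suppose that $u(0,t_0)$ lies on level $1$. The energy bound gives $s_-<0<s_+$ with $|s_\pm|\leq2e/c$ such that the loops $u(s_\pm,\cdot)$ avoid the levels in $[\frac34,\frac32]$. The graph of $u$ over $[s_-,s_+]\times S^1$ is a holomorphic curve in $\R\times S^1\times X$ for the usual almost complex structure determined by $J$ and $X_H$. Its part over the collar has area $O(e)$. It passes through the centre of a ball of fixed radius and has no boundary in this ball. For large $R$ this contradicts the monotonicity lemma. For spheres the monotonicity lemma applies directly.
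\end{proof}

The second lemma uses cut-off action functionals, as in McLean--Ritter \cite{MR}. Its conclusions are of the same type as \cite[Lem.~2.1]{Fau}, and $\omega$ need not be exact.

\begin{lemma}\label{lemfilter}
Let $u$ be a cylinder in $X$ from $x$ to $y$, where $x,y\in I\cup P\cup Q$.
\begin{itemize}
\item[(a)] If $x\in I\cup Q$, then $y\in I\cup Q$ and $u$ lies in $\{r\leq1{+}\delta\}$.
\item[(b)] If $x\in P_-\cup Q$, then $y\in P_-\cup Q$. If $x,y\in I$, then $u$ lies in $\{r\leq\frac12\}$.
\item[(c)] If $(x,y)$ is a local pair, then every loop $u(s,\cdot)$ meets $\{r\geq\frac12\}$.
\end{itemize}
\end{lemma}
\begin{proof}
On $\Delta_1=[\frac12,\frac34]$ and $\Delta_2=[1{+}\delta,1{+}2\delta]$ the Hamiltonian is linear, $H=\sigma_ir+c_i$. We have $c_1=\tau$, and $c_2\geq a$ because $h(1)=0$ and $h'\geq-a$. Let $\phi_i(r)$ vanish to the left of $\Delta_i$ and on $X_0$, have positive derivative in the interior of $\Delta_i$, and equal $r$ to the right of $\Delta_i$. Let $H_i$ be $H-c_i$ to the right of $\Delta_i$ and $\sigma_i\phi_i$ elsewhere. Then $d(\phi_i\alpha)(\cdot,X_H)=dH_i$ on all of $X$. The functional $\A_i(w)=\int w^*(\phi_i\alpha)-\int H_i\,dt$ therefore satisfies
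\[\frac{d}{ds}\A_i\big(u(s,\cdot)\big)=\int_0^1d(\phi_i\alpha)(\partial_su,J\partial_su)\,dt\geq0.\]
The integrand is positive wherever $\phi_i>0$ and $\partial_su\neq0$.

We have $\A_2=0$ on $I\cup Q$ and $\A_2=\A+c_2>0$ on $P$. So $x\in I\cup Q$ forces $y\in I\cup Q$, and it forces $\partial_su=0$ wherever $r>1{+}\delta$. A point of $u$ in this region would then stay fixed for all $s$, contrary to the asymptotics. This proves (a).

Similarly $\A_1=0$ on $I$, while $\A_1=\A+\tau$ is negative on $P_-\cup Q$ and positive on $P_0\cup P_+$. This proves (b).

If $x,y\in P$, then $\A_2>0$ along $u$. If $x,y\in P_-\cup Q$, then $\A_1<0$ along $u$. Both functionals vanish on loops in $\{r\leq\frac12\}$, which proves (c).
\end{proof}

\subsection{Stretching the neck}
By a \emph{stable trajectory} we mean an element of the Gromov--Floer compactification, that is, a chain of solutions of (\ref{eqfloer}) with trees of holomorphic spheres attached. Since $c_1(X)$ is arbitrary, $\mu(x)-\mu(y)$ need not be the index of a trajectory in $X$. The next proof uses indices only for curves in $\widehat Z$.

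\begin{lemma}\label{lemlocal}
Let $(x,y)$ be a local pair with $\mu(x)-\mu(y)\leq1$, and let $\veps$ be sufficiently small. Then the stable trajectories in $X$ from $x$ to $y$ of energy at most $2a$ are exactly the cylinders in $\widehat Z$ from $x$ to $y$. There are none if $\mu(x)\leq\mu(y)$. Otherwise they are regular of index $1$, finite in number up to shift, and of energy $\A(x)-\A(y)$.
\end{lemma}
\begin{proof}
\underline{Step 1}: There is $r_*>0$ such that, for all small $\veps$, every cylinder in $X$ from $x$ to $y$ of energy at most $2a$ lies in the part of $X$ identified with $[r_*,\infty)\times Z\subset\widehat Z$.

Take any sequence $u_\nu$ of such cylinders with $\veps_\nu\to0$. It suffices to show that a subsequence lies in a compact subset of $\widehat Z$. By Lem.~\ref{lemcross} the $u_\nu$ stay in a compact subset of $X$. We apply the compactness theorem for neck stretching \cite{BEHWZ}, in its version for Floer cylinders (see \cite{BO} and \cite[Sec.~9.5]{CO}). The Hamiltonian term on the neck causes no difficulty, because multiplying the radial coordinate of $\widehat Z$ by $e^{-\tau s}$ turns solutions there into holomorphic maps.

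A subsequence converges to a building whose top level lies in $\widehat Z$. Its domain is a chain of cylinders, which arise as limits of $s$-shifts of $u_\nu$ away from finitely many points, with trees of punctured spheres attached at those points. By Lem.~\ref{lemfilter}(c), every cylinder of the chain lies in the top level, and none of their ends $s\to\pm\infty$ escapes to $r=0$. The chain thus consists of possibly punctured cylinders $v_1,\dots,v_l$ in $\widehat Z$, where $v_j$ runs from $x_{j-1}$ to $x_j$ and $x=x_0,\dots,x_l=y$ are $1$-periodic orbits of $H$. There are no other components in the top level. They would be holomorphic curves without positive punctures, hence constant by Stokes' theorem.

Let $\gamma$ be the Reeb orbit at a puncture of $v_j$. It is homotopic in $X$ to the image under $u_\nu$ of a small circle, which bounds a disc in the domain. So $\gamma$ is contractible in $X$ and hence in $Z$. It follows that all $x_j$ are contractible, so that $|\A(x_j)|<a$.

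Now repeat the computation of Lem.~\ref{lemfilter} on $\widehat Z$, with a non-decreasing $\phi$ equal to $\frac34$ for $r\leq\frac12$ and to $r$ for $r\geq1$. If the Reeb orbits at the punctures of $v_j$ have periods $\ell_i$, then Stokes' theorem gives
\[0\leq\int d(\phi\alpha)(\partial_sv_j,J\partial_sv_j)\,ds\,dt=\A(x_{j-1})-\A(x_j)-\frac34\sum_i\ell_i.\]
Hence every $\ell_i$ is less than $3a$. By (R) and $n\geq3$, every puncture has $\mu_{CZ}(\gamma)+n-3\geq1$. Adding up (\ref{eqindex}), we get
\[1\geq\mu(x)-\mu(y)=\sum_j\ind v_j+\sum_\gamma\big(\mu_{CZ}(\gamma)+n-3\big).\]
As $\ind v_j\geq1$, a single puncture would make the right side at least $2$. So the building has no punctures and consists of its top level alone. The subsequence therefore lies eventually in a compact subset of $\widehat Z$.

\underline{Step 2}: Conversely, a given cylinder in $\widehat Z$ from $x$ to $y$ lies in $\{r>\veps\}$ for small $\veps$. It is then a cylinder in $X$ of energy $\A(x)-\A(y)<2a$, so by Step 1 it lies in $\{r\geq r_*\}$. For small $\veps$ the two sets of cylinders thus agree. They are regular of index $\mu(x)-\mu(y)$, so they exist only if this difference is $1$. There are finitely many local pairs, and we choose $\veps$ small enough for all of them. Then every cylinder in $X$ of energy at most $2a$ which joins a local pair lowers $\mu$ by at least $1$.

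\underline{Step 3}: Consider a stable trajectory from $x$ to $y$ of energy at most $2a$. If $x,y\in P$, then all its intermediate orbits lie in $P$, by Lem.~\ref{lemfilter}(a). If $x,y\in P_-\cup Q$, then they lie in $P_-\cup Q$, by Lem.~\ref{lemfilter}(b). Each of its cylinders therefore joins a local pair. By Step 2 there is at most one, and it avoids $X_0$.

No non-constant holomorphic sphere meets $X\setminus X_0$. To see this, integrate over the sphere the exact form $d(\phi\alpha)$, where $\phi=0$ on $X_0$ and $\phi'>0$ elsewhere. Hence there are no bubbles, and the trajectory is a single cylinder. The space of these trajectories is compact and regular of dimension zero, so it is finite.
\end{proof}

For a local pair with $\mu(x)-\mu(y)=1$ let $n_0(x,y)$ be the signed number of cylinders in $\widehat Z$ from $x$ to $y$, up to shift. Write $\langle B\rangle$ for the $\Q$-vector space spanned by a set $B$ of orbits, and $\langle B\rangle_j$ for its part of index $j$. We define
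\[\Theta:\langle P_+\rangle_1\to\langle Q\rangle_{-1},\qquad\Theta_{zx}:=\sum_{y\in P_-,\ \mu(y)=0}n_0(x,y)\,n_0(y,z).\]
This map depends only on the data on $\widehat Z$.

\subsection{The upper bound}
We quote the construction of the Floer differential in the following form.

\begin{theorem}[{\cite[Sec.~10 and Lem.~5.2.6]{Par}}; see also \cite{FO}]\label{thmcounts}
Consider a closed symplectic manifold with a compatible almost complex structure and a non-degenerate Hamiltonian, and let $E>0$. For contractible $1$-periodic orbits $x,y$ and $0<e\leq E$ there are numbers $n(x,y;e)\in\Q$, only finitely many of them non-zero, with the following properties.
\begin{itemize}
\item[(i)] If there is no stable trajectory from $x$ to $y$ of energy $e$, then $n(x,y;e)=0$. If all such trajectories are regular cylinders of index $1$, then $n(x,y;e)$ is their signed number up to shift.
\item[(ii)] $\sum_y\sum_{e'+e''=e}n(x,y;e')\,n(y,z;e'')=0$ for all $x,z$ and all $e\leq E$.
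\end{itemize}
\end{theorem}

Fix $\veps$ as in Lem.~\ref{lemlocal}. We claim that such numbers exist for $X$, with $E=2a$ and orbits in $I\cup P\cup Q$.

If $W'$ is strong, cut off both ends of $X$ beyond the level $2R$ of Lem.~\ref{lemcross}. Close them up by symplectic caps, which exist for all contact manifolds by \cite[Thm.~1.6]{CoE}. Extend $J_\veps$ and $H$ over the caps, keeping $H$ non-degenerate. By Lem.~\ref{lemcross}, a stable trajectory of energy at most $2a$ which starts in $I\cup P\cup Q$ stays below the level $R$. It is thus a trajectory in $X$, and it ends in $I\cup P\cup Q$. So Thm.~\ref{thmcounts} gives the claim.

If $W'$ is semipositive, no caps are needed. Lem.~\ref{lemcross} confines all relevant curves to a compact set, and we count cylinders as in \cite{HS} after a small generic perturbation of $J_\veps$ and $H$ which fixes $H$ to second order along the orbits. Property (ii) is the relation $\partial^2=0$. Property (i) follows from Gromov--Floer compactness and the implicit function theorem.

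\begin{proposition}\label{propupper}
$\rk\Theta\leq k+m$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be the Novikov field of series in $T$ with rational coefficients and real exponents. Put $d_{yx}=\sum_{e\leq2a}n(x,y;e)T^e\in\Lambda$. Let $x\in P_+$ have index $1$ and let $z\in Q$ have index $-1$. By (ii), all exponents in $\sum_yd_{zy}d_{yx}$ are larger than $2a$. We evaluate the terms of this sum with (\ref{eqdegrees}), Lem.~\ref{lemlocal} and (i).
\begin{itemize}
\item If $y\in P_+$, then $(x,y)$ is a local pair with $\mu(x)\leq\mu(y)$. So $d_{yx}=0$.
\item If $y\in Q$, or if $y\in P_-$ and $\mu(y)<0$, then $(y,z)$ is a local pair with $\mu(y)\leq\mu(z)$. So $d_{zy}=0$.
\item If $y\in P_-$ and $\mu(y)=0$, then $(x,y)$ and $(y,z)$ are local pairs with index difference $1$. These terms add up to $T^{\A(x)-\A(z)}\Theta_{zx}$.
\end{itemize}
Since $\A(x)-\A(z)<2a$, the remaining terms satisfy
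\[-\sum_{y\in I\cup P_0}\big(T^{\A(z)}d_{zy}\big)\big(d_{yx}T^{-\A(x)}\big)=\Theta_{zx}+\text{terms with positive exponents}.\]
As a matrix in $z$ and $x$, the left side has rank at most $|I|+|P_0|=k+m$ over $\Lambda$. Each minor of $\Theta$ is the constant term of the corresponding minor of the right side. Hence all minors of $\Theta$ of size larger than $k+m$ vanish.
\end{proof}

\section{Cobordisms and connected sums}\label{seccob}
\subsection{Attaching cobordisms to fillings}\label{secglue}
Let $(C,\lambda)$ be a Liouville cobordism with negative boundary $\Sigma$, and let $(W,\omega)$ be a filling of $\Sigma$. If $W$ is exact or strong, then so is $W\cup C$, after rescaling $\lambda$ and inserting a piece of the symplectization.

For weak fillings we follow \cite{MNW}. Put $\beta=\lambda|_{T\Sigma}$ and $\omega_\Sigma=\omega|_{T\Sigma}$. A collar of $\partial W$ has the form $\big((-c,0]\times\Sigma,\,\omega_\Sigma+d(\rho\beta)\big)$. The weak filling condition says that this form is symplectic for all $\rho\geq0$, and this defines the completion of $W$.

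Suppose that $[\omega_\Sigma]$ extends to a class in $H^2(C;\R)$. Represent the extension by a closed form $\eta$ which equals $\omega_\Sigma$ on a collar of $\Sigma$ and vanishes near each positive boundary component on which it is exact. For large $K$ the form $\eta+K\,d\lambda$ is symplectic on $C$, and $W\cup([0,K]\times\Sigma)\cup C$ is a weak filling of the positive boundary of $C$. It is strong along the components near which $\eta$ vanishes.

We use this only when $C$ is obtained by attaching $1$-handles to $[0,1]\times\Sigma$ and copies of $F$ or $L$. Then $[\omega_\Sigma]$ has an extension which is zero on these copies. Semipositivity depends only on the subgroup of $\R\times\mathbb{Z}$ formed by the values of $(\omega,c_1)$ on spherical classes. Since $\pi_2(F)=\pi_2(L)=0$, this subgroup is the same for $W$, $W\natural F$, $W\natural L$ and $W\natural\cdots\natural W$. These operations thus preserve semipositivity and admissibility. Boundary connected sums of Weinstein domains are Weinstein.

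\subsection{Moving a summand}
The following lemma adapts the vertical connected sum of Weinstein cobordisms \cite[Sec.~2]{CMP}. For Liouville cobordisms, the trajectory along which one takes the sum can be prescribed.

\begin{lemma}\label{lemvertical}
Let $(C,\lambda)$ be a connected Liouville cobordism. Let $\Sigma_-$ and $\Sigma_+$ be components of its negative and positive boundary. Then the manifold $C$ carries another Liouville cobordism structure, in which $\Sigma_\pm$ are replaced by $\Sigma_\pm\#S$ and the other boundary components are unchanged.
\end{lemma}
\begin{proof}
Choose an embedded arc $c:[0,1]\to C$ from $\Sigma_-$ to $\Sigma_+$ which meets $\partial C$ only at its ends and is an integral curve of the Liouville field near them. The covectors
\[\theta_t:=d\lambda\big(\dot c(t),\cdot\big)-\lambda_{c(t)}\in T^*_{c(t)}C\]
vanish for $t$ near $0$ and $1$. In a tubular neighbourhood of $c$ choose a function $f$ with
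\[f(c(t))=\int_0^t\theta_s\big(\dot c(s)\big)\,ds\qquad\text{and}\qquad df_{c(t)}=\theta_t,\]
which is constant near each end of $c$. The two ends lie on different boundary components, so $f$ extends to a function on $C$ which is locally constant near $\partial C$. The Liouville form $\lambda'=\lambda+df$ agrees with $\lambda$ near $\partial C$, and $c$ is an integral curve of its Liouville field.

The flow of this field therefore carries a small Darboux ball $B\subset\Sigma_-$ around $c(0)$ to $\Sigma_+$. It sweeps out an embedded tube $\{(t,p)\,|\,p\in B,\ 0\leq t\leq t_+(p)\}$ on which $\lambda'=e^t\beta$, where $\beta=\lambda|_{TB}$. Since $S$ is diffeomorphic to the standard sphere, $B\#S$ is the ball $B$ with another contact form $\beta'$, equal to $\beta$ near $\partial B$. Replace $e^t\beta$ by $e^t\beta'$ on the tube. The result is a Liouville form with the same Liouville field as $\lambda'$. At each end of the tube a Darboux ball has been replaced by $B\#S$.
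\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propmove}}}]
Let $\Sigma_-$ be the component of $\Sigma$ at which the sum with $S$ is taken. Join $[0,1]\times\Sigma$ to $L$ by a Weinstein $1$-handle between $\{1\}\times\Sigma_-$ and $M_-$. This gives a Liouville cobordism $C$ from $\Sigma$ to $M_+\sqcup(\Sigma\#M_-)$. Apply Lem.~\ref{lemvertical} to the component of $C$ containing $L$, with $\Sigma_+=M_+$. The same manifold $C$ becomes a Liouville cobordism from $\Sigma\#S$ to $Z\sqcup(\Sigma\#M_-)$. Attach it to $W$ as in Sec.~\ref{secglue}. The resulting filling $W'$ is strong along $Z$ and has the asserted type. As a smooth manifold it consists of $W$, a collar, $L$ and a $1$-handle.
\end{proof}

\section{The model filling}\label{secmodel}
\subsection{A Liouville domain with two boundary components}
For the reader's convenience we recall the construction of \cite{MNW} in the case we need.

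\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propL}}}]
Take a totally real number field of degree $n$ with real embeddings $\sigma_1,\dots,\sigma_n$. They embed its ring of integers as a lattice $\Gamma\subset\R^n$. Let $U$ be the group of totally positive units. Consider
\[\widetilde L=\big\{(q,p)\in\R^n\times\R^n\,\big|\,p_2,\dots,p_n>0,\ |\nu|\leq1\big\},\qquad\nu=p_1\cdots p_n,\qquad\lambda=\sum p_i\,dq_i.\]
The lattice acts by translation in $q$, and $u\in U$ acts by $(q_i,p_i)\mapsto(\sigma_i(u)q_i,\sigma_i(u)^{-1}p_i)$. Both actions preserve $\lambda$ and $\nu$. By Dirichlet's unit theorem, $(\log\sigma_2,\dots,\log\sigma_n)$ embeds $U$ as a lattice in $\R^{n-1}$. Hence $\Gamma\rtimes U$ acts freely, properly and cocompactly on the space $\R^{2n-1}$ with coordinates $(q,\log p_2,\dots,\log p_n)$. Let $M$ be the quotient. With $\nu$ as remaining coordinate, $L=\widetilde L/(\Gamma\rtimes U)$ is $[-1,1]\times M$.

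The Liouville field $Y=\sum p_i\partial_{p_i}$ satisfies $d\nu(Y)=n\nu$, so it points outwards along both boundary components. The Reeb fields are multiples of $X_\nu$. Their trajectories in $\widetilde L$ are straight lines on which $p$ is constant, so they never close up.
\end{proof}

\subsection{Reeb orbits and Symplectic Homology}\label{secchoice}
\begin{lemma}\label{lemreeb}
There is a contact form $\alpha_1$ on $Z$ with the following property. For every $D>0$ there is a non-degenerate contact form $\alpha\leq\alpha_1$ whose contractible Reeb orbits of period at most $D$ all have $\mu_{CZ}\geq1$.
\end{lemma}
\begin{proof}
By \cite[Prop.~2.2]{Zho}, which is extracted from \cite[Thms.~3.15, 3.17, 3.18]{Laz}, a flexibly fillable contact manifold with $c_1=0$ has the following property: below any given contact form, and for any large $D$, there is a contact form whose Reeb orbits of period less than $D$ are non-degenerate and have $\mu_{CZ}\geq1$. This gives a decreasing sequence of such forms on $S$, with $D_l\to\infty$. On $M_+$ take the fixed form from Prop.~\ref{propL}.

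Attaching thinner and thinner $1$-handles gives a non-increasing sequence of contact forms on $Z$. The orbits of the $l$-th form of period less than $D_l$ are those of $M_+\sqcup S$ together with orbits in the handle, and the latter have index at least $n$. See \cite[Prop.~1.4 and Secs.~3.4, 3.5]{Fau} or \cite[Thm.~3.15]{Laz}. The orbits in $M_+$ remain non-contractible in $Z$. Now take $D_l>D$, shrink the $l$-th form slightly and perturb it to a non-degenerate one.
\end{proof}

Let $W_0=L\natural F$, where this time the $1$-handle is attached to $M_+$. This is an exact filling of $Z\sqcup M_-$. It is homotopy equivalent to $M\vee F$, so $\pi_2(W_0)=0$ and both boundary components are $\pi_1$-injective. From now on, Floer homology has rational coefficients, is generated by contractible orbits and is graded by $\mu$.

For a contact form $\alpha$ on $Z$ let $FH(b,\pm)$ be the Floer homology of a Hamiltonian on the completion of $W_0$ with slope $b$ on the end $Z$ and a small slope $\pm\kappa$ on the end $M_-$. Increasing either slope gives a continuation map. As before, $\tau>0$ is smaller than all periods of $\alpha$.

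\begin{lemma}\label{lemranks}
There is a pair $(\alpha,a)$ as in Sec.~\ref{secsetup}, satisfying \textnormal{(R)}, such that
\begin{itemize}
\item[(a)] $FH(\tau,+)\to FH(a,+)$ has rank at most $m$,
\item[(b)] $FH(-a,+)\to FH(-\tau,+)$ has rank at most $2m$.
\end{itemize}
\end{lemma}
\begin{proof}
Symplectic Homology does not change when a subcritical handle is attached (\cite{Cie}, see also \cite{Fau,CO}), and it vanishes for flexible Weinstein domains \cite{BEE,MS}. As $\partial L$ has no contractible Reeb orbits, we get
\[SH_*(W_0)\cong SH_*(L)\oplus SH_*(F)\cong H_{*+n}(L,\partial L).\]
The total dimension of this space is $\dim H_*(M)\leq m$.

There are no contractible Reeb orbits on $M_-$, so the size of the positive slope on that end is irrelevant. The map in (a) is therefore the natural map from $H_{*+n}(W_0,\partial W_0)$ to the truncated group $SH^{<a}_*$ of the domain determined by $\alpha$.

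Consider this map first for the form $\alpha_1$ of Lem.~\ref{lemreeb}. Its source is finite-dimensional, and the direct limit of the targets is $SH_*(W_0)$. So it has rank at most $m$ for some slope $a_0$. For $\alpha\leq\alpha_1$ and $a\geq a_0$, the map for $(\alpha,a)$ factors through the map for $(\alpha_1,a_0)$, by the action filtered transfer map \cite[Sec.~5]{CO}. Choose $\alpha$ from Lem.~\ref{lemreeb} with $D=3a_0+3$, and then a number $a\in[a_0,a_0{+}1]$ which is not a period. This gives (R) and (a).

For (b), start with a Hamiltonian for $FH(a,-)$ and bend it, far out on the end $M_-$, from slope $-\kappa$ to slope $\kappa$. After a Morse perturbation this creates $m$ constant orbits and no others. By the argument of Lem.~\ref{lemfilter}(a) the old complex is a subcomplex of the new one, and the inclusion induces the continuation map $FH(a,-)\to FH(a,+)$. The kernel of this map thus has dimension at most $m$. The composition $FH(\tau,-)\to FH(a,-)\to FH(a,+)$ factors through the map in (a). Hence $FH(\tau,-)\to FH(a,-)$ has rank at most $2m$. Replacing $H_t$ by $-H_{-t}$ identifies the transpose of this map with the map in (b).
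\end{proof}

\subsection{The lower bound}
Fix $(\alpha,a)$ as in Lem.~\ref{lemranks}, and construct $H$, $J$ and $\Theta$ from this pair.

\begin{proposition}\label{proplower}
$\rk\Theta\geq b_n(F)-4m$.
\end{proposition}
\begin{proof}
Apply Sec.~\ref{secfloer} to $W'=W_0$, with $\veps$ as in Lem.~\ref{lemlocal}. After a small generic time-dependent perturbation of $J_\veps$ near the orbits, we obtain the ordinary Floer complex $C=\langle I\cup P\cup Q\rangle$, with homology $FH(a,+)$. The proof of Lem.~\ref{lemfilter} is not affected, since near the orbits each $\phi_i$ is $0$ or $r$. By exactness, all trajectories between orbits in $P\cup Q$ have energy less than $2a$. By Lem.~\ref{lemlocal} and compactness, the coefficient of $\partial$ for a local pair of index difference $1$ is therefore $n_0(x,y)$. Writing $\partial_{AB}$ for the component of $\partial$ from $\langle B\rangle$ to $\langle A\rangle$, we have
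\[\Theta=\partial_{QP_-}\partial_{P_-P_+}\quad\text{ on }\langle P_+\rangle_1.\]

By Lem.~\ref{lemfilter}, $C'=\langle P_-\cup Q\rangle$ and $C''=\langle I\cup Q\rangle$ are subcomplexes, and so is their intersection $\langle Q\rangle$. Put $C_I=C''/\langle Q\rangle$. We study the map induced by the inclusion $C_I\subset C/C'$ and the connecting map,
\[\iota:H_*(C_I)\to H_*(C/C')\qquad\text{and}\qquad\partial_*:H_*(C_I)\to H_{*-1}(\langle Q\rangle).\]

\underline{Step 1}: $\dim H_0(C_I)=b_n(F)$ and $\rk\iota\leq m$.

Let $G$ agree with $H$ on $\{r\leq\frac34\}$ and continue as a concave function of $r$, with slope $-2\tau$ for $r\geq\frac78$. Then $G\leq H$, because $H>-\tau/8$. The orbits of $G$ are the points of $I$, and its cylinders lie in $\{r\leq\frac12\}$ as in Lem.~\ref{lemfilter}(b). So its Floer complex is $C_I$. The slopes of $G$ are small, negative on the end $Z$ and positive on the end $M_-$. Hence $H_*(C_I)\cong H_{*+n}(W_0,M_-)$. In degree $0$ this is $H_n(F)$.

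Consider the continuation map $\sigma:C_I\to C$ of a monotone homotopy from $G$ to $H$ which is constant on $\{r\leq\frac34\}$. The homotopy adds the non-negative term $-\int\partial_sH_s\,dt$ to the derivative of $\A_1$, so $\A_1$ is still monotone along solutions. A solution starting in $I$ thus cannot end in $P_0\cup P_+$. If it ends in $I$, it lies in $\{r\leq\frac12\}$. There the equation is invariant under shifts, so the only rigid solutions are the constant ones. Hence $\sigma(p)-p\in C'$ for all $p\in I$. It follows that $\iota$ factors through the continuation map $FH(-2\tau,+)\to FH(a,+)$. This in turn factors through the map in Lem.~\ref{lemranks}(a).

\underline{Step 2}: $\dim\ker\partial_*\leq2m$.

Let $G'$ agree with $H$ on $\{r\leq1{+}2\delta\}$ and continue with slope $-a$. By Lem.~\ref{lemfilter}(a), whose proof also applies to $G'$, its Floer complex is $C''$. The projection $C''\to C_I$ is the transpose of the inclusion of the constant orbits into the complex of $-G'_{-t}$, which has the usual convex shape. The projection therefore induces the continuation map of Lem.~\ref{lemranks}(b). The image of this map is $\ker\partial_*$.

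\underline{Step 3}: By Steps 1 and 2 there is a subspace $E\subset H_0(C_I)$ of dimension at least $b_n(F)-3m$ on which $\iota$ vanishes and $\partial_*$ is injective. Take a class in $E$. Since it bounds in $C/C'$, it has a representative $p\in\langle I\rangle_0$ for which there are $x_+\in\langle P_+\rangle_1$ and $x_0\in\langle P_0\rangle_1$ with
\[\partial(x_++x_0)=p+y,\qquad y\in C'.\]
Here the $I$-component of a bounding chain has been absorbed in the choice of $p$. By (\ref{eqdegrees}), $Q$ has no elements of index $0$. So $y=\partial_{P_-P_+}x_++\partial_{P_-P_0}x_0$. The $Q$-component of the identity $\partial(p+y)=0$ now reads
\[\partial_{QI}\,p=-\Theta x_+-\partial_{QP_-}\partial_{P_-P_0}x_0.\]
The left side represents $\partial_*[p]$. Every class in $\partial_*E$ thus has a representative in the space $\im\Theta+\partial_{QP_-}\partial_{P_-P_0}\langle P_0\rangle$, whose dimension is at most $\rk\Theta+m$. Hence $b_n(F)-3m\leq\rk\Theta+m$.
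\end{proof}

\begin{proof}[\textnormal{\textbf{Proof of Proposition \ref{propfloer}}}]
The map $\Theta$ is defined on $\widehat Z$ without reference to a filling. Prop.~\ref{proplower}, together with Prop.~\ref{propupper} for the given filling $W'$, yields $b_n(F)-4m\leq\rk\Theta\leq k+m$.
\end{proof}

\end{document}
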